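\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ga}{\gamma}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathcal Fl}
\newcommand{\wS}{\widetilde S}
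\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title{Slodowy charts on affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Boixeda Alvarez and Hoang described the attracting loci of a torus in an affine Springer fiber in terms of a Slodowy variety. We extend this description to a full neighborhood of any point, for every topologically nilpotent regular semisimple element, elliptic or not. An \'etale neighborhood maps algebraically to the product of a Slodowy variety and a symplectic vector space, and this map is locally a homeomorphism onto a Lagrangian. All affine Spaltenstein varieties and all reduction type strata are shown to be equidimensional.
\end{abstract}

\section{Introduction}
This paper concerns the geometry of an affine Springer fiber $\Fl_\ga$ around a finite Springer fiber $\cB_e\subset\Fl_\ga$. For $\ga=ts$, Lusztig \cite{Lus} identified a locally closed part of $\Fl_\ga$ with a union of conormal bundles in $T^*(G/B)$. Boixeda Alvarez and Hoang \cite[Theorem 1.1]{BAH} extended this to elements $\ga$ of a Levi subalgebra, with the Slodowy variety $\wS_e$ in place of $T^*(G/B)$.

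Both results describe the points that are attracted to $\cB_e$ by a cocharacter of a torus fixing $\ga$. These points need not fill a neighborhood of $\cB_e$, even for $\ga=ts$ in $\mathfrak{sl}_3$ (Example~\ref{ex:imm}). When $\ga$ is elliptic the torus is trivial, and only $\cB_e$ itself is described.

\medskip
\noindent\textbf{Main result.}
For every $\ga$ we model a whole neighborhood of $\cB_e$ in $\Fl_\ga$ on a Lagrangian in $\wS_e\times V$. Here $V$ is a symplectic vector space of dimension $2(\dim\Fl_\ga-\dim\cB_e)$. The model is algebraic and equivariant. Restricting it to attracting loci gives back \cite[Theorem 1.1]{BAH}.

\subsection{Notation}
Let $G$ be a connected complex semisimple group. (The reductive case follows by passing to the adjoint group.) Let $(\,,)$ be the Killing form on $\fg$, let $\chi=(\chi_1,\dots,\chi_r)$ be the basic invariants, and let $\Delta$ be the discriminant. Write $\cN$ for the nilpotent cone and put $N=\dim G/B$. Adjoint orbits carry the symplectic form $\omega([x,a],[x,b])=(x,[a,b])$. For $e$ in a nilpotent orbit $\bO$ we put
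\[
d_e=d_\bO=\dim\cB_e=N-\tfrac12\dim\bO .
\]
All varieties and fiber products have the reduced structure.

Let $F=\C((t))$ and $\cO=\C[[t]]$, with valuation $v$. Let $\Lambda_0$ be the base point of $G(F)/G(\cO)$. For regular semisimple $\ga\in\fg(\cO)$ put
\[
\Gr_\ga=\{g\Lambda_0\mid \Ad(g^{-1})\ga\in\fg(\cO)\},\qquad d_\ga=\dim\Gr_\ga .
\]
Suppose that $\ga$ is topologically nilpotent. Reduction modulo $t$ gives a map $\Gr_\ga\to\cN/G$. For a $G$-variety $Z$ over $\cN$, we write $\Gr_{\ga,Z}$ for the pullback of $Z/G$. If $Z$ is an orbit, this is a reduction type stratum of \cite{Yun21}. If $Z=T^*(G/P)$ with its moment map $\mu_P$, it is the affine Spaltenstein variety $\Fl^P_\ga$. In particular $\Fl_\ga=\Fl^B_\ga$.

\subsection{The main theorem}
Let $L\subset G$ be a Levi subgroup with $\ga\in\fl(\cO)$, and let $T_e$ be the connected center of $L$. The choice $L=G$ is always allowed. Put $e=\ga\bmod t$, choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fl$, and set
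\[
S_e=e+\fg^f,\qquad \wS^P_e=\mu_P^{-1}(S_e),\qquad \wS_e=\wS_e^B .
\]
When they are nonempty, $\wS_e^P\subset T^*(G/P)$ and $S_e\cap\bO\subset\bO$ are smooth symplectic subvarieties of codimension $2(N-d_e)$.

We call a quasi-finite morphism to a symplectic variety \emph{Lagrangian} if each component of the source has half the dimension of the target and the symplectic form pulls back to zero on the smooth locus. For a $T_e$-variety $Z$ with a marked fixed point and a cocharacter $\nu$ of $T_e$, let $Z(\nu)$ be the attracting locus of that point. As in \cite{BAH}, the attracting locus of $\Lambda_0$ in $\Gr_\ga$ is denoted by $D_\ga(\nu)$. The preimages of $D_\ga(\nu)$ and $S_e(\nu)$ in $\Fl_\ga$ and $\wS_e$ are $\widetilde D_\ga(\nu)$ and $\wS_e(\nu)$.

\begin{thm}\label{main}
Let $\ga\in\fl(\cO)$ be topologically nilpotent and regular semisimple in $\fg(F)$, and put $K=d_\ga-d_e$. There are a symplectic representation $V$ of $T_e$ of dimension $2K$, an affine $T_e$-variety $U$ with a fixed point $u$, and equivariant morphisms
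\[
(\Gr_\ga,\Lambda_0)\xleftarrow{\ \pi\ }(U,u)\xrightarrow{\ \phi\ }\bigl((S_e\cap\cN)\times V,\,(e,0)\bigr),
\]
with $\pi$ \'etale and $\phi$ quasi-finite, which have the following properties.
\begin{enumerate}
\item The two induced maps $U\to\cN/G$ are isomorphic. Thus for every parabolic $P$ we have Cartesian squares
\[
\begin{tikzcd}
\Fl^P_\ga\arrow[d] & U^P\arrow[l]\arrow[d]\arrow[r,"\Phi^P"] & \wS^P_e\times V\arrow[d]\\
\Gr_\ga & U\arrow[l,"\pi"']\arrow[r,"\phi"] & (S_e\cap\cN)\times V .
\end{tikzcd}
\]
\item In the classical topology, $\phi$ maps a neighborhood of $u$ homeomorphically onto a closed analytic subset of a neighborhood of $(e,0)$.
\item Every $\Phi^P$ is Lagrangian. So is the restriction of $\phi$ over $(S_e\cap\bO)\times V$, for every nilpotent orbit $\bO$.
\item For every $\nu$, the maps $\pi$ and $\phi$ restrict to isomorphisms
\[
D_\ga(\nu)\cong U(\nu)\cong S_e(\nu)\times V(\nu).
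\]
They also restrict to isomorphisms between the unions over all $\nu$. In particular
\[
\bigcup_\nu\widetilde D_\ga(\nu)\cong\bigcup_\nu\bigl(\wS_e(\nu)\times V(\nu)\bigr).
\]
\end{enumerate}
\end{thm}

The theorem applies at any point $g\Lambda_0$ of $\Gr_\ga$, after replacing $\ga$ by $\Ad(g^{-1})\ga$. Forgetting the factor $V$ in (4) gives compatible trivial affine bundles $\widetilde D_\ga(\nu)\to\wS_e(\nu)$ in Cartesian squares, which is the statement of \cite[Theorem 1.1]{BAH}. We do not claim that our maps coincide with the ones constructed there.

One would like $\pi$ to be an open embedding and $\phi$ an immersion. Appendix~\ref{app} shows that each of these is impossible in general.

\subsection{Minimal affine Springer fibers}
A generic lift $\ga\in e+t\fg(\cO)$ of a nilpotent $e$ has $K=0$ by \cite[Proposition 8.2]{KL}. So $V=0$, and we obtain the following.

\begin{cor}
For every nilpotent $e\in\fg$ and every generic lift $\ga$ of $e$, a classical neighborhood of $\cB_e$ in $\Fl_\ga$ is homeomorphic, by a holomorphic map, to a closed Lagrangian in a neighborhood of $\cB_e$ in $\wS_e$.
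\end{cor}

The same holds for the very minimal elements of \cite{BAH}, which have $K=0$ by definition. For those, $e$ is regular in a Levi subalgebra. The corollary has no such restriction.

\subsection{Applications}
The following statements are proved in Section~\ref{s:app}. The first two hold for every topologically nilpotent regular semisimple $\ga$.
\begin{enumerate}
\item The variety $\Fl^P_\ga$ is empty or of pure dimension $d_\ga-\dim P/B$. Equidimensionality was proved for very minimal $\ga$ in \cite[\S5.4]{BAH}.
\item The stratum $\Gr_{\ga,\bO}$ is empty or of pure dimension $d_\ga-d_\bO$, and its closure is $\Gr_{\ga,\overline\bO}$. Equidimensionality was proved for very minimal $\ga$ and Richardson $\bO$ in \cite[\S5.4]{BAH}. Yun \cite[\S1.2]{Yun26} proved for all $\ga$ that a nonempty stratum has at least one component of this dimension, and that the strata of all larger orbits are then nonempty.
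\item For a class of homogeneous $\ga$, which includes elliptic elements, a Zariski open subset of $\Fl_\ga$ is homeomorphic to an explicit closed Lagrangian in $\wS_e$.
\end{enumerate}

\noindent\textbf{Future directions.}
For homogeneous $\ga$, the fiber $\Fl_\ga$ is homeomorphic to a Lagrangian in a symplectic space $\mathcal M_\ga$ \cite{BBAMY}. For very minimal $\ga$, \cite{BAH} asks for such a space containing $\wS_e$ as an open subset. Theorem~\ref{main} proves the local form of this expectation, up to homeomorphism. We do not construct $\mathcal M_\ga$. We also do not know whether $U$ can always be taken Zariski open when $K=0$.

\subsection{Summary of the proof}
As in \cite{BAH}, we reach $S_e$ through the projection $e+\fm^\perp\to S_e$ of Gan and Ginzburg \cite{GG}. The difficulty is that, away from the attracting loci, the reduction of $\Ad(g^{-1})\ga$ need not lie in $e+\fm^\perp$. We move it there by modifying $g$ at other points of $\bP^1$.
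\begin{enumerate}
\item \textbf{Step 1.} In Section~\ref{s:rat} we replace $\ga$ by a rational function of $t$ with simple poles, whose centralizer splits over a rational curve.
\item \textbf{Step 2.} In Section~\ref{s:mor} we take residues. This maps a neighborhood of the base point in the product of $\Gr_\ga$ with an auxiliary variety isotropically to $\cN\times X$, where $X$ is a product of semisimple orbits.
\item \textbf{Step 3.} In Section~\ref{s:proof} we remove the auxiliary directions by a symplectic reduction. It is the Gan--Ginzburg reduction on $\cN$ and a linear reduction in a chart of $X$. The transversality that makes $\pi$ \'etale also makes $\phi$ locally injective.
\end{enumerate}
The passage to a global curve follows Laumon \cite{Lau} and Ng\^o \cite{Ngo}, and Proposition~\ref{homeo} is a local version of Ng\^o's product formula. The space $\cN\times X$ carries the classical Garnier--Gaudin system. Our use of it to bound dimensions follows the usual argument for Hitchin fibers; see \cite{Gin,BKV}.

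\section{Rational models of regular semisimple elements}\label{s:rat}
For $z\in\C$, let $\cO_z\subset F_z$ be the completions at $t=z$, with valuation $v_z$.

\subsection{Results from the literature}
The following facts hold for any connected reductive group and any regular semisimple $\eta\in\fg(\cO)$, with centralizer $T_\eta$.
\begin{itemize}
\item[(F1)] $\Gr_\eta$ is locally of finite type, of dimension $\frac12(v(\Delta(\eta))-c_\eta)$. Here $c_\eta$ is the rank of $T_\eta$ minus its split rank \cite{KL,Bez}.
\item[(F2)] The open locus in $\Gr_\eta$ where the reduction is regular is one $T_\eta(F)$-orbit and is dense \cite[Lemme 3.3.1, Proposition 3.10.1]{Ngo}.
\item[(F3)] Maximal tori over $F$ are classified up to conjugacy by their monodromy, a conjugacy class in the Weyl group \cite[\S1, Lemma 2]{KL}.
\item[(F4)] Let $\nu$ be a cocharacter fixing $\eta$, and let $\fn\subset\fg$ be the sum of its positive weight spaces. The attracting locus of $\Lambda_0$ in $\Gr_\eta$ is $\Gr_\eta\cap\exp(t^{-1}\fn[t^{-1}])\Lambda_0$. It is an affine space of dimension $v(\det(\ad\eta|_\fn))$. See \cite[\S5]{KL} and \cite[\S4.1]{BAH}; the proof does not use topological nilpotence.
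\end{itemize}

\subsection{Extending the centralizer to the projective line}
Theorem~\ref{main} is unaffected if we conjugate $\ga$ by an element of $L_1=\ker(L(\cO)\to L)$.

\begin{lem}\label{torus}
After conjugating $\ga$ by $L_1$, there is a maximal subtorus $\cT$ of the constant group $L$ over $\bP^1\setminus\{0,1\}$ whose Lie algebra $\fh$ satisfies:
\begin{enumerate}
\item $\ga\in\fh(F)$;
\item $\fh(F_1)\cap\fg(\cO_1)$ contains an element whose value at $1$ is regular in $\fg$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\theta=t/(1-t)$, and fix a maximal torus $T_L\subset L$. Represent the monodromy of $T_\ga\subset L_F$ by an element of finite order $m$ in the normalizer of $T_L$. This element equals $\lambda(\zeta)$ for a cocharacter $\lambda$ of $L$ and a primitive $m$-th root of unity $\zeta$. The torus $\Ad(\lambda(\theta^{1/m}))T_L$ descends to $\C[\theta^{\pm1}]$. By (F3) it is $L(F)$-conjugate to $T_\ga$. Since $L(F)=L_1\cdot L(\C[\theta^{\pm1}])$, we obtain (1).

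Choose a topologically nilpotent regular semisimple $\eta\in\fh(F_1)\cap\fl(\cO_1)$. By (F2), the regular locus of its affine Springer fiber for $L$ meets the open cell $L(\bP^1\setminus\{1\})\Lambda_0$. So there is $g\in L(\bP^1\setminus\{1\})$ with $g(0)=1$ such that $\Ad(g^{-1})\eta$ is integral at $1$ and its value is regular nilpotent in $\fl$. Conjugate $\cT$ and $\ga$ by $g^{-1}$. Adding a generic element of the center of $\fl$ to $\Ad(g^{-1})\eta$ gives (2).
\end{proof}

Extend $\fh$ to a subbundle of $\fg\times\bP^1$. The torus $\cT$ splits over the cyclic cover $\tau^m=\theta$, which is again a projective line. Let $T$ be the fiber of $\cT$ at $\infty$, and let $w$ be the monodromy acting on $T$. Choose a subtorus $T'$ with $T=(T^w)^\circ\times T'$.

\subsection{Replacing $\ga$ by a rational function}
\begin{pro}\label{rational}
In Theorem~\ref{main} we may assume that $\ga$ is a rational section of $\fh$ of the form
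\[
\ga=ts+e+\sum_{j=1}^k\frac{t\,s_j}{t-a_j},
\]
with distinct $a_j\in\C\setminus\{0,1\}$, and that the following hold.
\begin{enumerate}
\item The elements $s,s_1,\dots,s_k$ are regular semisimple, and $\ga(1)$ is regular.
\item There are distinct points $z_i\in\C\setminus\{0,1\}$ with $\ga(z_i)=0$, and Borel subalgebras $\fb_i\supset\fh|_{z_i}$, whose nilradicals satisfy $\sum_i\fn_i+\fg^e=\fg$.
\end{enumerate}
\end{pro}
\begin{proof}
We first check that $\ga$ can be perturbed; compare \cite[\S3.5]{Ngo}. The gradients $\nabla\chi_i(\ga)$ span a lattice $\Xi$ in $\fh(F)$. If $\ga'\in\fh(F)$ is close enough to $\ga$, its gradients span the same lattice and $\ga'-\ga\in t\Xi$. If either $\Ad(g^{-1})\ga$ or $\Ad(g^{-1})\ga'$ is integral, then so is $\Ad(g^{-1})\Xi$. Hence $\Gr_\ga=\Gr_{\ga'}$, with the same reductions modulo $t$.

Next we choose the $z_i$. The intersection $\fh_0=\bigcap_{z\ne0,1}\fh|_z$ is the Lie algebra of a torus, so $\fg=\fh_0\oplus\fh_0^\perp$. It commutes with $\ga$, so $\fh_0\subset\fg^e$. The pairs $(z,\fb\supset\fh|_z)$ form a finite \'etale cover of $\bP^1\setminus\{0,1\}$, and their nilradicals span $\sum_z(\fh|_z)^\perp=\fh_0^\perp$. By continuity, omitting finitely many values of $z$ does not change this span. So we can choose pairs $(z_i,\fb_i)$ one at a time, with distinct $z_i\neq\infty$, until $\sum_i\fn_i=\fh_0^\perp$.

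Choose distinct points $a_1,\dots,a_k$ different from $0$, $1$ and the $z_i$, and put $\mathsf D=[\infty]+\sum_j[a_j]$. Consider the sections of $\fh(\mathsf D)$ that vanish at the $z_i$ and agree with $\ga$ to a fixed high order at $0$. For large $k$, the vanishing of $H^1$ shows that they form a nonempty affine space, which surjects onto the fiber at each other point. By Lemma~\ref{torus}(2), a generic member satisfies (1).
\end{proof}

We keep these assumptions through Section~\ref{s:proof}. Let $\Sigma$ consist of $0$, $1$ and the zeros of $\Delta(\ga)$. Put $C=\bP^1\setminus\Sigma$; it contains $\infty$ and the $a_j$. For $z\in\Sigma$, let $\Gr_\ga^{(z)}$ be the affine Springer fiber of $\ga\in\fg(\cO_z)$. Put
\[
n=(k+1)N .
\]
The function $\Delta(\ga)$ has a pole of order $2N$ at each of the $k+1$ poles of $\ga$, so it has $2n$ zeros. The correction term in (F1) equals $\dim T'$ at $z=0,1$ and vanishes elsewhere. Therefore
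\begin{equation}\label{count}
\dim T'+\sum_{z\in\Sigma\setminus\{0\}}\dim\Gr^{(z)}_\ga=n-d_\ga .
\end{equation}

\section{Morphisms to a product of adjoint orbits}\label{s:mor}

\subsection{Two lemmas on morphisms}
An \emph{arc} at a point of a variety is a $\C[[\epsilon]]$-point centered there.

\begin{lem}\label{arcs}
Let $\psi:Z\to Z'$ be a morphism of varieties that is injective on arcs at $z$. Then $\psi$ maps a classical neighborhood of $z$ homeomorphically onto a closed analytic subset of a neighborhood of $\psi(z)$. If moreover every arc at $\psi(z)$ lifts to an arc at $z$, this subset is a neighborhood of $\psi(z)$.
\end{lem}
\begin{proof}
Suppose $(z,z)$ were in the closure of the complement of the diagonal in $Z\times_{Z'}Z$. A curve through $(z,z)$ meeting this complement would give two different arcs with the same image. So $\psi$ is injective near $z$. It is then finite as a map of analytic germs, which gives the first claim. Under the second hypothesis, a germ of a function that vanishes on the image vanishes on all arcs, and so is zero.
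\end{proof}

Let $X$ be a smooth symplectic variety. Call $\psi:Z\to\cN\times X$ \emph{isotropic} if, for each orbit $\bO$, the form on $\bO\times X$ pulls back to zero on every smooth locally closed subvariety of $\psi^{-1}(\bO\times X)$.

\begin{lem}\label{isotropy}
\begin{enumerate}
\item If $\psi$ is isotropic, the form on $T^*(G/P)\times X$ pulls back to zero on the smooth locus of $Z\times_\cN T^*(G/P)$.
\item Suppose that a smooth dense open subset $Z^\circ\subset Z$ maps to $\bO_{\rm reg}\times X$, and that the form pulls back to zero on $Z^\circ$. Then $\psi$ is isotropic.
\end{enumerate}
\end{lem}
\begin{proof}
A differential form that vanishes on a dense open subset of a variety vanishes after pullback to any smooth variety. This follows from resolution of singularities and generic smoothness; compare \cite[Proposition 1.3.30]{CG}.

On $\mu_P^{-1}(\bO)$, consider the difference between the form of $T^*(G/P)$ and the pullback of the form of $\bO$. By the moment map equation, its kernel contains the tangent spaces of the $G$-orbits. It also vanishes on the fibers of $\mu_P$, because they are projective and the form of $T^*(G/P)$ is exact. So the two forms agree on any smooth variety mapping to $\mu_P^{-1}(\bO)$. This proves (1).

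For (2), let $\widetilde Z$ be the closure of $Z^\circ$ in $Z\times_\cN T^*(G/B)$. The form of $T^*(G/B)\times X$ vanishes on all smooth subvarieties of $\widetilde Z$. The map $\widetilde Z\to Z$ is surjective, so each irreducible subvariety of $\psi^{-1}(\bO\times X)$ is dominated by one of them. Now apply the previous paragraph.
\end{proof}

\subsection{Constructing a morphism over $\fg/G$}
From now on $X=\prod_j\Ad(G)s_j$, so that $\dim(\cN\times X)=2n$. We identify a point $(x,y_1,\dots,y_k)$ of $\fg\times X$ with the rational function
\[
\xi=ts+x+\sum_j\frac{t\,y_j}{t-a_j}.
\]
Thus $x$ and $y_j$ are the residues of $\xi\,dt/t$ at $0$ and $a_j$. A tangent vector $\dot\xi$ is a rational function with poles only at the $a_j$. For a rational $\fg$-valued function $\eta$ without poles at $0$ and the $a_j$, define a covector by
\begin{equation}\label{ell}
\ell_\eta(\dot\xi)=(\eta(0),\dot x)+\sum_j(\eta(a_j),\dot y_j)
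=\sum_{p\in\{0,a_1,\dots,a_k\}}\operatorname{Res}_p\,(\eta,\dot\xi)\frac{dt}t .
\end{equation}
Put
\begin{align*}
H&=\{\xi\in\fg\times X\mid\chi(\xi)=\chi(\ga)\}\subset\cN\times X,\\
\cZ&=\{g\in G(C)\mid g(\infty)\in T',\ \Ad(g^{-1})\ga\text{ has no pole on }\Sigma\}.
\end{align*}
The map $g\mapsto((gG(\cO_z))_z,\,g(\infty))$ is an open embedding
\begin{equation}\label{open}
\cZ\subset\Gr_\ga\times\prod_{z\in\Sigma\setminus\{0\}}\Gr^{(z)}_\ga\times T'.
\end{equation}
Indeed, by Beauville--Laszlo gluing, a point of $\prod_{z\in\Sigma}G(F_z)/G(\cO_z)$ is a $G$-bundle on $\bP^1$ trivialized over $C$. The bundle is trivial on an open locus, and there a global trivialization is determined by its value at $\infty$.

Let $T_e$ act on $\cZ$ by conjugation. We have an equivariant morphism
\[
\Psi:\cZ\to H,\qquad g\mapsto\Ad(g^{-1})\ga .
\]
Its $\cN$-component is $\Ad(g^{-1})\ga\bmod t$. So $\Psi$ and the projection $\cZ\to\Gr_\ga$ induce the same map to $\cN/G$.

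\begin{pro}\label{homeo}
The map $\Psi$ is a bijection from the arcs at $1\in\cZ$ to the arcs at $\ga\in H$. Hence it is a homeomorphism between classical neighborhoods of these points.
\end{pro}
\begin{proof}
Let $R=\C[[\epsilon]]$, and let $\xi\in H(R)$ be an arc at $\ga$. As sections of $\fg\otimes\cO(\mathsf D)$ over $C_R$, both $\ga$ and $\xi$ are everywhere regular semisimple, and they have the same invariants. So the solutions of $\Ad(g^{-1})\ga=\xi$ form a $\cT$-torsor over $C_R$.

Let $C'\to C$ be the cyclic cover that splits $\cT$. The ring of functions on $C'_R$ is obtained from a polynomial ring in one variable over $R$ by inverting linear polynomials with complex coefficients. It is therefore factorial, and its units congruent to $1$ modulo $\epsilon$ form the group $1+\epsilon R$. It follows that the torsor has sections over $C'_R$ congruent to $1$, and that these form a principal homogeneous space under $\ker(T(R)\to T)\cong\ft\otimes\epsilon R$.

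The finite Galois group acts on this affine space. By averaging, its fixed points form a principal homogeneous space under $\ft^w\otimes\epsilon R$. These fixed points are the solutions $g\in G(C_R)$ with $g\equiv1$. Each has $g(\infty)\in T(R)$, since $\ga$ and $\xi$ have the same leading coefficient $s$. Exactly one has $g(\infty)\in T'(R)$. The last claim follows from Lemma~\ref{arcs}.
\end{proof}

\begin{pro}\label{Psi isotropic}
The morphism $\Psi:\cZ\to\cN\times X$ is isotropic.
\end{pro}
\begin{proof}
By (F2), the points $g$ for which $\xi=\Psi(g)$ has a regular value at every $z\in\Sigma$ form a smooth dense open subset. By Lemma~\ref{isotropy}(2) it suffices to consider such a point. Two tangent vectors give $\eta_i=g^{-1}\dot g_i\in\fg(C)$, with $\eta_i(\infty)\in\ft$ and $\dot\xi_i=[\xi,\eta_i]$. Consider
\[
\beta=(\xi,[\eta_1,\eta_2])\frac{dt}t=(\dot\xi_1,\eta_2)\frac{dt}t .
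\]
Its residues at the $a_j$ add up to the symplectic form of $X$ on the two vectors. Near $\infty$, the function $\dot\xi_1$ is orthogonal to the centralizer of $\xi/t$. Hence $\dot\xi_1(\infty)\perp\ft$, and the residue at $\infty$ is zero.

At $z\in\Sigma$, the operator $\ad\xi$ has constant rank on $\fg(\cO_z)$, so its image is saturated. Thus $\dot\xi_i=[\xi,\kappa_i]$ with $\kappa_i\in\fg(\cO_z)$, and $\beta=(\xi,[\kappa_1,\kappa_2])\,dt/t$. The residue is zero for $z\ne0$, and it is $\omega(\dot x_1,\dot x_2)$ for $z=0$. The residue theorem finishes the proof.
\end{proof}

\subsection{A lower bound for dimensions}
\begin{pro}\label{lower}
Let $Z$ be a nilpotent orbit closure or $T^*(G/P)$, and write $\dim Z=2(N-\delta)$. For every topologically nilpotent regular semisimple $\ga$, all components of $\Gr_{\ga,Z}$ have dimension at least $d_\ga-\delta$.
\end{pro}
\begin{proof}
Any point of $\Gr_\ga$ can be moved to $\Lambda_0$ by conjugating $\ga$. So it suffices to bound the local dimension at points over $\Lambda_0$, with $\ga$ as in Proposition~\ref{rational} for $L=G$.

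For $a\in\C\setminus\{0,a_1,\dots,a_k\}$, the function $\xi\mapsto\chi_i(\xi(a))$ has differential $\ell_\eta$, where $\eta=a\nabla\chi_i(\xi(a))/(a-t)$. The function $[\xi,\eta]$ has no pole at $a$ or $\infty$, so up to sign it is the Hamiltonian vector. This vector preserves $\chi(\xi)$. Hence all the functions $\chi_i(\xi(a))$ Poisson commute.

The variety $Z\times X$ is irreducible of dimension $2(n-\delta)$, and it is generically symplectic. So its image under $\xi\mapsto\chi(\xi)$ has dimension at most $n-\delta$. Every component of the fiber $H\times_\cN Z$ therefore has dimension at least $n-\delta$. By Proposition~\ref{homeo}, the same bound holds for the local dimension of $\cZ\times_\cN Z$ at points over $1$. By \eqref{open} and \eqref{count}, $\cZ\times_\cN Z$ is open in the product of $\Gr_{\ga,Z}$ with a variety of dimension $n-d_\ga$.
\end{proof}

\section{Proof of main theorem}\label{s:proof}

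\subsection{Description of the auxiliary directions}
The auxiliary factors in \eqref{open} may be singular at the base point. We choose a smooth $T_e$-stable branch of each.

Let $z\in\Sigma\setminus\{0,1\}$. Over $\cO_z$ the torus $\cT$ is conjugate to a constant torus. Choose a Borel subalgebra $\fb_z\subset\fg(\cO_z)$ containing $\fh(\cO_z)$, with nilradical $\fn_z$. For $z=z_i$ we take the one that lifts $\fb_i$. Put
\[
Y_z=\Gr^{(z)}_\ga\cap\exp(\fn_z\otimes F_z)\Lambda_0 .
\]
By (F4), $Y_z$ is smooth of dimension $\frac12v_z(\Delta(\ga))=\dim\Gr_\ga^{(z)}$. Let $Y_1$ be the regular locus of $\Gr^{(1)}_\ga$. It is the orbit $\cT(F_1)\Lambda_0$, by (F2) and Proposition~\ref{rational}(1). Then
\[
Y=\prod_{z\in\Sigma\setminus\{0\}}Y_z\times T'
\]
is a smooth $T_e$-variety of dimension $n-d_\ga$, by \eqref{count}.

Let $TY$ be its tangent space at the base point. Through \eqref{open}, it consists of the $\eta\in\fg(C)$ that have no pole at $0$, satisfy $\eta(\infty)\in\operatorname{Lie}T'$, and at each $z\in\Sigma\setminus\{0\}$ are congruent modulo $\fg(\cO_z)$ to some $\eta_z$ as follows.
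\begin{itemize}
\item For $z\neq1$, we have $\eta_z\in\fn_z\otimes F_z$ and $[\ga,\eta_z]\in\fn_z$. These conditions are necessary, and they define a space of dimension $\dim Y_z$.
\item For $z=1$, the element $\eta_1\in\fh(F_1)$ is \emph{bounded}, meaning that all roots take integral values on it. Indeed, the neutral component of the maximal bounded subgroup of $\cT(F_1)$ has countable index, so its orbit is open in $Y_1$.
\end{itemize}

Let $\Omega=\cZ\cap(\Gr_\ga\times Y)$. Let $\mathcal J$ be the kernel of
\[
\Psi^*:\widehat\cO_{\fg\times X,\ga}\to\widehat\cO_{\Omega,1},
\]
and let $\Theta\subset T_\ga(\fg\times X)$ be the tangent space of the formal subscheme defined by $\mathcal J$. It contains $d\Psi(T_1\Omega)$, but it can be larger. Let $V'$ be the tangent space of $X$ at $(s_j)_j$. Then $E=[e,\fg]\oplus V'$ is the tangent space of the symplectic leaf through $\ga$. Put
\[
I=d\Psi(TY)=\{[\ga,\eta]\mid\eta\in TY\}\subset E\cap\Theta .
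\]

\begin{pro}\label{tangent}
\begin{enumerate}
\item The map $TY\to I$ is an isomorphism.
\item The projection $I\to[e,\fg]$ is surjective.
\item $E\cap\Theta$ is $\omega$-orthogonal to $I$. In particular $I$ is isotropic.
\end{enumerate}
\end{pro}
\begin{proof}
(1) Suppose that $\eta\in TY$ and $[\ga,\eta]=0$. Then $\eta$ is a rational section of $\fh$. By the root decomposition it has no pole at $z\ne0,1$, and it is bounded at $0$ and $1$. Its root values are thus regular functions on the complete cyclic cover, so they are constant. Hence $\eta(\infty)\in\ft^w\cap\operatorname{Lie}T'=0$, and $\eta=0$.

(2) Since $\ga(z_i)=0$, the function $y/(t-z_i)$ lies in $TY$ for every $y\in\fn_i$. Its image in $[e,\fg]$ is $-[e,y]/z_i$. Now use Proposition~\ref{rational}(2).

(3) Let $\dot\xi\in\Theta$. The ideal $\mathcal J$ contains the equations of $H$, so $(\nabla\chi_i(\ga),\dot\xi)=0$ for all $i$. That is,
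\begin{equation}\label{perp}
\dot\xi\perp\fh .
\end{equation}
We claim also that
\begin{equation}\label{branch}
\dot\xi\in\fb_z+[\ga,\fg(\cO_z)]\qquad\text{for }z\in\Sigma\setminus\{0,1\}.
\end{equation}

To prove this, conjugate by $G(\cO_z)$ so that $\cT$ and $\fb_z=\fb(\cO_z)$ are constant. Let $\fn^-$ be the opposite nilradical. The operator $\ad\ga$ is injective on $\fn^-(\cO_z)$, and its image has a finite-dimensional complement $Q$. Let $(R,\mathfrak r)$ be a complete Noetherian local $\C$-algebra with residue field $\C$, and let $\xi\in\fg(R[[t-z]])$ be congruent to $\ga$ modulo $\mathfrak r$. By induction on the powers of $\mathfrak r$, there is a unique $y\in\fn^-\otimes\mathfrak r[[t-z]]$ such that the $\fn^-$-component $q(\xi)$ of $\Ad(\exp y)\xi$ lies in $Q\otimes\mathfrak r$. By uniqueness this is functorial in $R$. So $q$ is a $Q$-valued formal function on $\fg\times X$ at $\ga$. Its differential is the projection to
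\[
\fg(\cO_z)/(\fb_z+[\ga,\fg(\cO_z)])\cong Q .
\]
Now take $R=\widehat\cO_{\Omega,1}$, with universal element $g$, and $\xi=\Ad(g^{-1})\ga$. By the definition of $Y_z$ and (F4), we have $g=g'g''$, where $g'$ is a loop in the unipotent radical of the Borel subgroup, $g''\in G(R[[t-z]])$, and both are congruent to $1$. Then $\Ad(g'')\xi=\Ad(g'^{-1})\ga$ takes values in $\fb$. Write $g''=b\exp y$, with $b$ in the Borel subgroup and $y\in\fn^-\otimes\mathfrak r[[t-z]]$. Then $\Ad(\exp y)\xi$ takes values in $\fb$, so $q(\xi)=0$. Thus the components of $q$ lie in $\mathcal J$, which proves \eqref{branch}.

Let $\eta\in TY$. By \eqref{ell} and the residue theorem, $-\ell_\eta(\dot\xi)$ is the sum of the residues of $(\eta,\dot\xi)\,dt/t$ at $\infty$ and at the points $z\in\Sigma\setminus\{0\}$. At $z$ we may replace $\eta$ by $\eta_z$. The residues at $\infty$ and $1$ vanish by \eqref{perp}. The others vanish by \eqref{branch}, because $\eta_z\perp\fb_z$ and $[\ga,\eta_z]$ is integral. So $\ell_\eta(\dot\xi)=0$. Finally, for $\dot\xi\in E$ we have $\ell_\eta(\dot\xi)=\omega(\dot\xi,[\ga,\eta])$.
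\end{proof}

\subsection{Proof of parts (1)--(3)}
\textbf{Step 1.} We set up the reduction. Choose opposite Borel subalgebras containing $s_j$, with nilradicals $\fn^\pm$. They are $T_e$-stable, since $s_j\in\fl$. The map
\[
\exp(\fn^-)\times\fn^+\to\Ad(G)s_j,\qquad(g,y)\mapsto\Ad(g)(s_j+y)
\]
is an open embedding. It pulls the symplectic form back to $-d(y,g^{-1}dg)$, the canonical form on $T^*\exp(\fn^-)\cong T^*\fn^-$. Taking the product over $j$, we identify the symplectic representation $V'$ with an open neighborhood of $(s_j)_j$ in $X$, equivariantly and symplectically.

Let $\fg=\bigoplus_i\fg(i)$ be the grading by $\ad h$. Let $\fm$ be the sum of $\fg(\le-2)$ and a $T_e$-stable Lagrangian subspace of $\fg(-1)$ for the form $(e,[\cdot,\cdot])$. Put $M=\exp\fm$. By \cite[Lemma 2.1]{GG}, the action map
\[
M\times S_e\to e+\fm^\perp
\]
is an isomorphism. Let $\rho_0:e+\fm^\perp\to S_e$ be the resulting projection. The kernel of its differential at $e$ is $W_0=[e,\fm]$. This is a Lagrangian subspace of $[e,\fg]$, so it equals $[e,\fg]\cap\fm^\perp$.

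Put $I'=I\cap(W_0\oplus V')$. By Proposition~\ref{tangent}(2), it has codimension $\dim\fm=N-d_e$ in $I$. An element of $I\cap[e,\fg]$ is orthogonal to $I$, hence to the projection $[e,\fg]$ of $I$, and so it is zero. Thus $I'$ injects into $V'$. Its image is isotropic, because $I$ and $W_0$ are. Choose a $T_e$-stable isotropic subspace $W_1\subset V'$ that is perfectly paired with this image, and define
\[
V=W_1^\perp/W_1,\qquad \cC=(e+\fm^\perp)\times W_1^\perp\subset\fg\times V'.
\]
We have $\dim W_1=(n-d_\ga)-(N-d_e)=kN-K$ and $\dim V'=2kN$. Hence $\dim V=2K$.

Let $\rho:\cC\to S_e\times V$ be the product of $\rho_0$ and the quotient map. The kernel of $d\rho$ at $\ga$ is $W=W_0\oplus W_1$, and its orthogonal in $E$ is $E\cap T_\ga\cC$. By construction $I\cap T_\ga\cC=0$, and $\dim I=\dim W=\operatorname{codim}\cC$. So $\omega$ pairs $I$ and $W$ perfectly. Together with Proposition~\ref{tangent}(3), this gives
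\begin{equation}\label{transverse}
T_\ga(\fg\times X)=I\oplus T_\ga\cC,\qquad W\cap\Theta=0 .
\end{equation}

\medskip\noindent
\textbf{Step 2.} We define the chart. Near $1$, the subscheme $\Psi^{-1}(\cC)$ of $\Omega$ is cut out by $\dim Y$ equations. Their Jacobian along $Y$ is invertible, by \eqref{transverse} and Proposition~\ref{tangent}(1). So the projection $\pi$ from this subscheme to $\Gr_\ga$ is \'etale at $u=1$. The ind-scheme $G(C)$ is ind-affine, and invariant functions separate the fixed point $u$ from closed stable subsets that do not contain it. Hence $u$ has a $T_e$-stable affine neighborhood $U$ in $\Psi^{-1}(\cC)$ on which $\pi$ is \'etale. Put
\[
\phi=\rho\circ\Psi:U\to(S_e\cap\cN)\times V .
\]
For $g\in U$, write $\Ad(g^{-1})\ga\bmod t=\Ad(m)x$, with $m\in M$ and $x\in S_e$. The loop $gm$ depends algebraically and equivariantly on $g$, and it represents $\pi(g)$. The reduction of $\Ad((gm)^{-1})\ga$ is $x$, the first component of $\phi(g)$. This proves (1).

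\medskip\noindent
\textbf{Step 3.} By \eqref{transverse}, $\rho$ is injective on the tangent space of the formal subscheme of $\cC$ defined by $\mathcal J$. So it is a closed immersion on that subscheme. Two arcs at $u$ with the same image under $\phi$ therefore have the same image under $\Psi$. By Proposition~\ref{homeo} they are equal. Lemma~\ref{arcs} now gives (2). The locus where $\phi$ is quasi-finite is open and $T_e$-stable, and it contains $u$. We shrink $U$ so that it lies in this locus.

\medskip\noindent
\textbf{Step 4.} On $\cC\cap(\bO\times V')$, the symplectic form is invariant under $M\times W_1$, and the orbits of this group lie in its kernel. So it is the pullback under $\rho$ of the form on $(S_e\cap\bO)\times V$. By Proposition~\ref{Psi isotropic}, $\phi$ is isotropic. By Lemma~\ref{isotropy}(1), each $\Phi^P$ pulls the symplectic form back to zero. These maps are quasi-finite, and
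\[
\dim\bigl((S_e\cap\bO)\times V\bigr)=2(d_\ga-d_\bO),\qquad
\dim(\wS_e^P\times V)=2(d_\ga-\dim P/B)
\]
whenever the varieties are nonempty. Therefore
\[
\dim\pi^{-1}(\Gr_{\ga,\bO})\le d_\ga-d_\bO,\qquad \dim U^P\le d_\ga-\dim P/B .
\]
Since $\pi$ is \'etale and $\Gr_{\ga,\bO}$ is open in $\Gr_{\ga,\overline\bO}$, Proposition~\ref{lower} gives the opposite inequalities for every component. This proves (3). \qed

\subsection{Attracting loci and proof of part (4)}
We first compute the weights of $V$. For a nonzero character $\alpha$ of $T_e$, put $\Delta_\alpha=\det(\ad\ga|_{\fg_\alpha})$.

\begin{lem}\label{weights}
We have $\dim V_\alpha=v(\Delta_\alpha)-\dim\fg^f_\alpha$. Consequently
\[
\dim D_\ga(\nu)=\dim S_e(\nu)+\dim V(\nu).
\]
\end{lem}
\begin{proof}
As representations of $T_e$, we have $E\cong V\oplus W\oplus W^*$ and $W^*\cong I\cong TY$. Also
\[
\dim E_\alpha=(k+1)\dim\fg_\alpha-\dim\fg^f_\alpha .
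\]
At $z\in\Sigma\setminus\{0,1\}$, a root $\beta$ of $\fn_z$ contributes $v_z(\beta(\ga))$ dimensions of weight $\beta|_{T_e}$ to $TY$. So $z$ contributes $v_z(\Delta_\alpha)$ to $\dim I_\alpha+\dim I_{-\alpha}$. The torus $T_e$ acts trivially on $Y_1$ and $T'$. Moreover $\Delta_\alpha(1)\neq0$, because the centralizer of the regular element $\ga(1)\in\fl$ lies in $\fl$.

The function $\Delta_\alpha$ has $(k+1)\dim\fg_\alpha$ poles, counted with multiplicity, and all its zeros lie in $\Sigma$. Therefore
\[
\dim I_\alpha+\dim I_{-\alpha}=(k+1)\dim\fg_\alpha-v(\Delta_\alpha).
\]
Subtracting gives the first formula. For the second, sum over the $\alpha$ with $\langle\alpha,\nu\rangle>0$ and use (F4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(4)]
The varieties $U(\nu)$, $D_\ga(\nu)$ and $S_e(\nu)\times V(\nu)$ are affine, and $\nu$ contracts each of them to a point. The maps $\pi$ and $\phi$ are injective near $u$. By contraction they are injective on $U(\nu)$, and by the graded Nakayama lemma they are finite there.

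Let $x\in D_\ga(\nu)$. For small $|a|$, the path $\nu(a)x$ lifts to a path $\tilde x(a)$ in $U$ with $\tilde x(0)=u$. The point $\nu(a)^{-1}\tilde x(a)$ lies in the finite set $\pi^{-1}(x)$, so it does not depend on $a\ne0$. It thus belongs to $U(\nu)$. Hence $U(\nu)\to D_\ga(\nu)$ is a finite bijection onto an affine space, and so an isomorphism. By Lemma~\ref{weights}, $U(\nu)\to S_e(\nu)\times V(\nu)$ is then a finite injection between affine spaces of the same dimension. It too is an isomorphism.

Let $U^0=\bigcup_\nu U(\nu)$; only finitely many different sets occur in this union. We claim that $\phi|_{U^0}$ is unramified at $u$. Invariant functions on $U^0$ are constant, so $T_uU^0$ has no zero weight. By \eqref{transverse}, a vector $\eta\in T_uU$ killed by $d\phi$ satisfies $[\ga,\eta]=0$. It is then a section of $\fh$, and has weight zero. This proves the claim.

So each of $\pi$ and $\phi$ maps $U^0$ finitely onto the corresponding union, and the scheme-theoretic fiber over the marked point is the reduced point $u$. Each map is therefore an isomorphism over a $T_e$-stable open neighborhood of the marked point. Such a neighborhood is the whole union. The last assertion of (4) follows from (1).
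\end{proof}

\section{Applications}\label{s:app}

\subsection{Equidimensionality and closure relations}
\begin{thm}
Let $\ga$ be topologically nilpotent and regular semisimple.
\begin{enumerate}
\item For every parabolic $P\subset G$, all components of $\Fl_\ga^P$ have dimension $d_\ga-\dim P/B$.
\item For every nilpotent orbit $\bO$, all components of $\Gr_{\ga,\bO}$ have dimension $d_\ga-d_\bO$, and
\[
\overline{\Gr_{\ga,\bO}}=\bigcup_{\bO'\subset\overline\bO}\Gr_{\ga,\bO'} .
\]
\end{enumerate}
\end{thm}
\begin{proof}
The dimensions are given by Theorem~\ref{main}(3), applied at each point of $\Gr_\ga$. By Proposition~\ref{lower}, all components of the closed subset $\Gr_{\ga,\overline\bO}$ have dimension at least $d_\ga-d_\bO$. The strata with $\bO'\ne\bO$ have smaller dimension. So $\Gr_{\ga,\bO}$ is dense in $\Gr_{\ga,\overline\bO}$.
\end{proof}

Springer fibers are equidimensional. It follows that the preimage of $\Gr_{\ga,\overline\bO}$ in $\Fl_\ga$ is a union of irreducible components of $\Fl_\ga$.

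\subsection{A global chart in certain homogeneous cases}
Let $\fg(-d)$ be the lowest nonzero weight space of $\ad h$. Suppose that $e+e_1$ is regular semisimple for some $e_1\in\fg(-d)$, so that it is a regular semisimple cyclic element in the sense of \cite{EKV}. Put $\ga=e+te_1$. The case $e=0$ is Lusztig's element $ts$. The nilpotent of type $(2p,2p)$ in $\mathfrak{sp}_{4p}$ gives an elliptic example.

\begin{pro}
Let $U$ be the intersection of $\Gr_\ga$ with the open cell $G(\C[t^{-1}])\Lambda_0$. There is a finite bijective morphism over $\cN/G$
\[
\phi:U\to H_e=\{x\in S_e\mid\chi(x+te_1)=\chi(\ga)\}.
\]
The preimage of $H_e$ in $\wS_e$ is a closed Lagrangian. It is homeomorphic to a Zariski open neighborhood of $\cB_e$ in $\Fl_\ga$.
\end{pro}
\begin{proof}
Represent points of $U$ by loops $g\in G(\C[t^{-1}])$ with $g(\infty)=1$. Then $\Ad(g^{-1})\ga=\ev(g)+te_1$ with $\ev(g)\in\cN$. Let $\C^\times$ act on loops by
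\[
(a\cdot g)(t)=\Ad(a^{-h})\,g(a^{-d-2}t),
\]
and put $x_a=a^2\Ad(a^{-h})x$ for $x\in\fg$. Then $a\cdot\ga=a^{-2}\ga$ and $\ev(a\cdot g)=\ev(g)_a$. All weights on $t^{-1}\fg[t^{-1}]$ are at least $2$. So $U$ is contracted to $\Lambda_0$, and $\ev(g)_a=e+O(a^2)$. This means that
\[
\ev(g)\in e+\fg(\le0)\subset e+\fm^\perp .
\]
Put $\phi=\rho_0\circ\ev$. It takes values in $H_e$, since $M$ fixes $e_1$.

Let $x\in H_e$. For all $a\in\C$, the element $x_a+e_1$ lies in the regular semisimple orbit of $e+e_1$. Torsors under a torus over $\mathbb A^1$ are trivial, and maps from $\mathbb A^1$ to a torus are constant. So there is a unique $\kappa:\mathbb A^1\to G$ with
\[
\kappa(0)=1,\qquad \Ad(\kappa(a)^{-1})(e+e_1)=x_a+e_1 .
\]
By uniqueness, $\Ad(a^h)\kappa(a)$ depends only on $t=a^{-d-2}$. It defines the unique $g\in G(\C[t^{\pm1}])$ with $\Ad(g^{-1})\ga=x+te_1$ and $\lim_{a\to0}a\cdot g=1$.

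All weights on $t\fg[t]$ are negative, so the base point of the affine Grassmannian at $\infty$ is repelling. Hence $g$ has no pole at $\infty$. Write $g=g'm$, with $g'(\infty)=1$ and $m\in\exp\fg(<0)$. Then $g'\in U$, and $\Ad(m)x=\ev(g')$ lies in $e+\fg(\le0)$. As $\ad e$ is injective on $\fg(-1)$, this forces $m\in\exp\fg(\le-2)\subset M$. Thus $\phi(g')=x$, and the uniqueness of $g$ shows that $g'$ is the only preimage. So $\phi$ is bijective. It is finite by the graded Nakayama lemma.

The proof of Proposition~\ref{Psi isotropic} shows that $\ev$ is isotropic. Here $\Sigma=\{0\}$, there are no $a_j$, and the residue at $\infty$ vanishes because $\eta_2(\infty)=0$. As in Step 4 above, $\phi$ is isotropic. So the preimage of $H_e$ in $\wS_e$ is isotropic. It has pure dimension $d_\ga\ge d_e$, and hence it is Lagrangian.
\end{proof}

\appendix
\section{Two examples}\label{app}

\begin{exa}[$U$ cannot always be Zariski open]
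Let $\fg=\mathfrak{sp}_4$, and let $s$ be regular and diagonal. Identify the abelian nilradical $\mathfrak u$ of the Siegel parabolic with the space of binary quadratic forms. For $y\in\mathfrak u$ we have
\[
\Ad(\exp(-y/t))(ts)=ts+x,\qquad x=[s,y].
\]
This embeds $\mathfrak u$ in $\Gr_{ts}$, and the fiber of $\Fl_{ts}$ over the point with coordinate $x$ is $\cB_x$. If $\det x\ne0$, then $x$ is subregular and $\cB_x$ is a chain of three lines. The two outer lines correspond to the two isotropic lines of $x$. Since $\det x$ is not a square in $\C(\mathfrak u)$, monodromy exchanges them over every dense Zariski open subset of $\{\det x\neq0\}$.

Now let $e\in\mathfrak u$ be nondegenerate and $\ga=e+ts$. A translate of the family above passes through $\Lambda_0\in\Gr_\ga$. Suppose that $\Fl_\ga\to\Gr_\ga$ were pulled back from $\wS_e\to S_e$ over a Zariski neighborhood of $\Lambda_0$. The only point of $S_e$ with a one-dimensional fiber is $e$. So the family $\cB_x$ would be a product over a dense open subset of $\mathfrak u$, a contradiction.
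\end{exa}

\begin{exa}[$\phi$ cannot always be an immersion]\label{ex:imm}
Let $\fg=\mathfrak{sl}_3$ and $\ga=ts$, with $s$ regular and diagonal. Then $e=0$ and $V=0$. Choose a diagonal matrix $\delta\ne0$ with $\tr\delta=\tr(s\delta)=0$, and a matrix $y$ of rank one with diagonal part $\delta$. Then $y^2=ysy=0$, so the line $a\mapsto(1+ay/t)\Lambda_0$ lies in $\Gr_\ga$. Since $\delta\ne0$, this line meets the attracting loci only at $\Lambda_0$.

The tangent space of the reduced variety $\Gr_\ga$ at $\Lambda_0$ contains $y/t$. It is stable under the diagonal torus, so it contains $\delta/t$. Any $\phi$ satisfying Theorem~\ref{main}(1) has the form $\Ad(\kappa)(\ev\circ\,\pi)$ near $u$, for a map $\kappa$ to $G$. As $\ev(\Lambda_0)=0$, its differential sends $\delta/t$ to $\Ad(\kappa(u))[s,\delta]=0$. So $\phi$ is not an immersion.
\end{exa}

\begin{thebibliography}{BBAMY}
\bibitem[BKV]{BKV} D.~Baraglia, M.~Kamgarpour and R.~Varma, \emph{Complete integrability of the parahoric Hitchin system}, arXiv:1608.05454.
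\bibitem[Bez]{Bez} R.~Bezrukavnikov, \emph{The dimension of the fixed point set on affine flag manifolds}, Math. Res. Lett. 3 (1996), 185--189.
\bibitem[BBAMY]{BBAMY} R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen and Z.~Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, arXiv:2209.14695.
\bibitem[BAH]{BAH} P.~Boixeda Alvarez and D.~K.~Hoang, \emph{Affine Springer fibers and Slodowy varieties}, arXiv:2611.15962.
\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[EKV]{EKV} A.~G.~Elashvili, V.~G.~Kac and E.~B.~Vinberg, \emph{Cyclic elements in semisimple Lie algebras}, Transform. Groups 18 (2013), 97--130.
\bibitem[GG]{GG} W.~L.~Gan and V.~Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002), 243--255.
\bibitem[Gin]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001), 511--519.
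\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988), 129--168.
\bibitem[Lau]{Lau} G.~Laumon, \emph{Fibres de Springer et jacobiennes compactifi\'ees}, in Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.
\bibitem[Lus]{Lus} G.~Lusztig, \emph{Remarks on affine Springer fibres}, Bull. Inst. Math. Acad. Sin. (N.S.) 15 (2020), 1--7.
\bibitem[Ng\^o]{Ngo} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010), 1--169.
\bibitem[Yun21]{Yun21} Z.~Yun, \emph{Minimal reduction type and the Kazhdan--Lusztig map}, arXiv:2010.13642.
\bibitem[Yun26]{Yun26} Z.~Yun, \emph{Perverse filtration on the cohomology of affine Springer fibers}, arXiv:2606.01507.
\end{thebibliography}
\end{document}
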